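\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\cI{\mathcal I}
\newcommand\cF{\mathcal F}
\newcommand\cE{\mathcal E}
\newcommand\cQ{\mathcal Q}
\newcommand\cN{\mathcal N}
\newcommand\Hk{\mathcal H^{\kappa}_\infty}
\newcommand\dimm{\underline{\dim}_H}
\newcommand\ep{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sys}{sys}

\begin{document}
\title[Khintchine's divergence theorem for ergodic measures]
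{Khintchine's divergence theorem for ergodic measures on self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A ubiquity theorem starts from a sequence of balls whose limsup set has full
measure. In the heterogeneous theorem of Daviaud \cite{Da}, this measure $\mu$
can be any probability measure, so the first task in an application is to check
that $\mu(\limsup B_n)=1$. Suppose that the balls are centered at the rationals
$n/q$ with radii $o(q^{-2})$, and that $\mu$ is carried by a Cantor set. This task
is then the metric form of Mahler's question \cite{Ma} on rational approximation
in the middle-third Cantor set; see also \cite[Section 10.1]{KLW}. The variant of
that question treated in \cite{Da} concerns a larger set, for which the Lebesgue
measure can serve as reference.

Let $W(\psi)$ be the set of real numbers $x$ such that $\|qx\|<\psi(q)$ for
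infinitely many $q$. For monotonic $\psi$, Khintchine's theorem says that
$W(\psi)$ has full Lebesgue measure if $\sum\psi(q)$ diverges, and is null
otherwise. Two kinds of results are known for fractal measures.

The first kind concerns self-similar measures, whose digits are independent.
Simmons and Weiss \cite{SW} proved that $\mu(W(\psi))=1$ for $\psi(q)=\ep/q$.
Khalil and L\"uthi \cite{KL} obtained Khintchine's dichotomy for rational systems
with the open set condition and large dimension. B\'enard, He and Zhang
\cite{BHZ} then proved it for every non-atomic self-similar measure on the line.
For the Hausdorff dimension theory which followed, see \cite{HL}. The second kind
allows any dependence between the digits, but needs arithmetic. Einsiedler,
Fishman and Shapira \cite{EFS} proved that $\liminf q\|qx\|=0$ almost surely for
every ergodic measure of positive entropy of the map $x\mapsto bx \bmod 1$, where
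$b$ is an integer. Their proof uses measure rigidity and gives no rate.

The purpose of this article is to dispense with both independence and arithmetic,
and to obtain the rate of Khintchine's theorem. We consider any finite system of
contracting similarities of $\R$, with arbitrary real parameters and arbitrary
overlaps, and any ergodic measure whose projection $\mu$ has positive dimension.
We prove that
\[
\liminf_{q\to+\infty}\ q\log q\,\|qx\|=0\qquad\text{for $\mu$-almost every }x .
\]
More precisely, the divergence part of Khintchine's theorem holds for all these
measures up to a factor $\log\log q$. It holds with no loss as soon as the
conditional entropies of the digits converge at least as fast as
$(\log n)^{-1-\ep}$. To our knowledge, even the fact that $\mu$ gives no mass to
badly approximable numbers is new in this generality.

The idea is to freeze the tail of the coding of $x$ and to vary its first digits.
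This produces a finite cloud of lattices, which are all driven by the same tail.
We show that at most times, a definite proportion of the cloud enters the cusp at
the expected rate. Hence, if $x$ is not in $W(\psi)$, the late digits of $x$ must
give information about its first digits. Stationarity leaves only a summable
amount of such information.

Several ingredients have a history. Varying the first digits is the starting
point of Host's theorem \cite{Ho}. The use made here of the summability of
conditional mutual informations is in the spirit of Tao's entropy decrement
argument \cite{Ta}. The cloud is studied in three phases: positive dimension,
growth of dimension by a projection theorem, and spectral gap. This is the scheme
of \cite{BFLM,LM,BH,BHZ}, and \cite{BHZ} is the closest earlier work. There the
scheme is applied to the law of a random walk. Here it is run along a single
trajectory, with local entropy averages as in \cite{HS}.

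\section{Definitions and main statements}

Logarithms and entropies are in base $2$. For $x\in\R$, $\|x\|$ is the distance
from $x$ to $\Z$. The length of an interval $U$ is $|U|$. The Hausdorff content
$\Hk(E)$ is the infimum of $\sum|U_i|^\kappa$ over the countable covers of $E$ by
intervals. The lower Hausdorff dimension of a measure is
\[
\dimm(\mu)=\mathop{\mathrm{ess\,inf}}_{x\sim\mu}\ \liminf_{\rho\to0}
\frac{\log\mu(B(x,\rho))}{\log\rho}.
\]

\subsection{Ergodic measures on self-similar sets}

Let $\Lambda$ be a finite set. A self-similar IFS of $\R$ is a family
$S=\{f_i\}_{i\in\Lambda}$ of affine maps with slopes $0<|r_i|<1$. Its attractor is
denoted by $K$. For a word $v=v_1\cdots v_n$, set
$f_v=f_{v_1}\circ\cdots\circ f_{v_n}$ and $r_v=r_{v_1}\cdots r_{v_n}$. The coding
map $\pi:\Lambda^\N\to K$ is given by $\pi(w)=\lim_n f_{w_1\cdots w_n}(0)$.

\begin{definition}
Let $m$ be a shift-invariant probability measure on $\Lambda^\N$, and let
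$(w_n)_{n\in\Z}$ be the associated stationary process. Its conditional entropies
are
\[
h_n(m)=H(w_0\mid w_1,\dots,w_n).
\]
They form a non-increasing sequence whose limit is the entropy $h(m)$.
\end{definition}

\subsection{Statement of the main result}

\begin{theorem}\label{main}
Let $S$ be a self-similar IFS of $\R$, let $m$ be an ergodic shift-invariant
probability measure on $\Lambda^\N$, and let $\mu=m\circ\pi^{-1}$. Assume that
$\dimm(\mu)>0$. Let $\psi:\N\to(0,+\infty)$ be such that $q\psi(q)$ is
non-increasing. Then
\[
\mu(W(\psi))=1
\]
in each of the following two cases:
\begin{enumerate}
\item $\displaystyle\sum_{q\ge3}\frac{\psi(q)}{\log\log q}=+\infty$;
\item $\displaystyle\sum_{q\ge1}\psi(q)=+\infty$ \ and \
$\displaystyle\sum_{n\ge1}\frac{h_n(m)-h(m)}{n}<+\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
(1) No separation condition is imposed on $S$, and no mixing condition on $m$.
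Under the open set condition \cite{FH}, or under exponential separation
\cite{JR}, the assumption $\dimm(\mu)>0$ is equivalent to $h(m)>0$.

(2) The entropy condition in case (2) is weak. Quasi-Bernoulli measures, for
instance, satisfy the much stronger property $\sum_n(h_n(m)-h(m))<+\infty$.

(3) The divergence of $\sum\psi(q)$ cannot be weakened, since it is necessary for
the Lebesgue measure and for self-similar measures \cite{BHZ}.

(4) Theorem \ref{main} falls short of a complete Khintchine dichotomy in two
respects. We do not prove the convergence part for general ergodic measures, and
we do not remove the factor $\log\log q$ in case (1).
\end{remark}

\subsection{Applications}

\begin{corollary}\label{corlog}
Let $\mu$ be as in Theorem \ref{main}. For $\mu$-almost every
$x=[a_0;a_1,a_2,\dots]$,
\[
\liminf_{q\to+\infty}q\log q\,\|qx\|=0\qquad\text{and}\qquad
\limsup_{n\to+\infty}\frac{a_n}{n}=+\infty .
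\]
\end{corollary}

The first item below makes the theorem of \cite{EFS} quantitative and extends it
to non-integer bases. The second one concerns Mahler's question for invariant
Cantor sets which need not contain any non-trivial self-similar subsystem.

\begin{corollary}\label{corsets}
Let $\psi$ be as in case (1) of Theorem \ref{main}.
\begin{enumerate}
\item Let $\beta>1$ be a real number. If $\mu$ is an ergodic invariant measure of
positive entropy for $x\mapsto\beta x\bmod1$, then $\mu(W(\psi))=1$.
\item Let $S$ satisfy the strong separation condition, and let $F$ be the image
under $\pi$ of a closed shift-invariant set. If $\dim_HF>0$, then
$\dim_H(F\cap W(\psi))=\dim_HF$.
\end{enumerate}
\end{corollary}

Theorem \ref{main} also applies to $\psi/2$. By the criterion recalled in
\cite[Section 2.1]{Da}, the balls $B(n/q,\psi(q)/q)$ which meet $K$ are therefore
$\mu$-asymptotically covering. This is the covering hypothesis of the
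heterogeneous ubiquity theorem.

\medskip

In Section \ref{sec-main}, Theorem \ref{main} is deduced from an estimate on
clouds of lattices, Proposition \ref{surv}. That estimate is proved in Section
\ref{sec-surv}. The corollaries are proved in Section \ref{sec-appl}.

\section{Proof of Theorem \ref{main}}\label{sec-main}

Fix $S$, $m$ and $\mu$ as in Theorem \ref{main}, and $\kappa$ with
$0<2\kappa<\dimm(\mu)$. Set $\underline r=\min|r_i|$ and $\overline r=\max|r_i|$.
The law of $(w_n)_{n\in\Z}$ is denoted by $\PP$, and $h_n$ stands for $h_n(m)$.

\subsection{Preliminary facts}

A probability measure $\Xi$ on $[0,1]$ is called \emph{$A$-Frostman} if
$\Xi(U)\le A|U|^\kappa$ for every interval $U$. By Frostman's lemma \cite{Ca}, a
Borel set $E\subset[0,1]$ with $\Hk(E)>0$ carries an $A$-Frostman measure with
$A\lesssim1/\Hk(E)$.

\subsubsection*{The space of lattices}
Let $X=SL_2(\R)/SL_2(\Z)$ be the space of unimodular lattices of $\R^2$. It
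carries the Haar probability measure $m_X$, and the distance induced by a
right-invariant Riemannian metric. An element $g$ acts on $X$ as a
$\|\Ad g\|$-Lipschitz map. Set
\[
a_t=\begin{pmatrix}2^{t/2}&0\\0&2^{-t/2}\end{pmatrix},\qquad
u(\theta)=\begin{pmatrix}1&\theta\\0&1\end{pmatrix},\qquad\text{so that }\
a_tu(\theta)=u(2^t\theta)a_t .
\]
Let $\sys(z)$ be the \emph{squared} length of a shortest non-zero vector of $z$.
For $|\theta|\le1$, the map $u(\theta)$ changes $\sys$ by a factor less than $3$.
On $\{\sys<1\}$, the function $\log\sys$ is smooth, with bounded Lie derivatives
of each positive order. Moreover $m_X(\sys<p)$ is proportional to $p$ for $p<1$.

We use three standard facts, in which $c_0\in(0,1)$ and the implied constants are
absolute.
\begin{itemize}
\item[(L1)] The map $\xi\mapsto\exp(\xi)z$ is $2$-bi-Lipschitz on the ball of
radius $c_0\sys(z)$ of $\mathfrak{sl}_2(\R)$. Its image contains the ball of
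center $z$ and radius $c_0\sys(z)/2$.
\item[(L2)] For $t\ge0$, $z\in X$ and $F$ smooth with finite $C^1$ norm,
\[
\Big|\int_0^1F(a_tu(s)z)\,ds-m_X(F)\Big|\lesssim\sys(z)^{-1}\,2^{-c_0t}\,\|F\|_{C^1}.
\]
\item[(L3)] For $\phi\in C_c^\infty(X)$ and $g\in SL_2(\R)$,
\[
\Big|\int\phi(gz)\phi(z)\,dm_X(z)-m_X(\phi)^2\Big|\lesssim\|g\|^{-c_0}\,\mathcal S(\phi)^2,
\]
where $\mathcal S$ is an $L^2$ Sobolev norm of fixed order.
\end{itemize}
Fact (L2) is the equidistribution of long horocycles. In this form, it is the
case of the Lebesgue measure in \cite[Theorem B]{BHZ}. Fact (L3) is the decay of
matrix coefficients; see \cite[Section 3]{KM}.

To $\xi=\left(\begin{smallmatrix}\xi_0&\xi_+\\ \xi_-&-\xi_0\end{smallmatrix}\right)
\in\mathfrak{sl}_2(\R)\simeq\R^3$ we attach the polynomial
$R_\xi(\theta)=\xi_+-2\xi_0\theta-\xi_-\theta^2$. Then
\begin{equation}\label{ad}
\Ad(a_tu(\theta))\,\xi=
\begin{pmatrix}-R'_\xi(\theta)/2&2^tR_\xi(\theta)\\2^{-t}\xi_-&R'_\xi(\theta)/2\end{pmatrix}.
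\end{equation}
Since $R_\xi$ has degree at most $2$, for $\xi\ne0$ and $\rho>0$,
\begin{equation}\label{sublevel}
\{\theta\in[0,1]:|R_\xi(\theta)|\le\rho\|\xi\|\}\ \text{ is covered by two
intervals of length }O(\sqrt\rho).
\end{equation}

\subsubsection*{Unpredictability of the digits}
Let $Y=\pi(w_1w_2\cdots)$, which has law $\mu$. For an integer $t\ge0$, set
\[
Y_t=2^{-t}\lfloor2^tY\rfloor,\qquad\theta_t=2^t(Y-Y_t)\in[0,1),\qquad
n(t)=\min\{n\ge0:|r_{w_1\cdots w_n}|\le2^{-t}\}.
\]
Let $\cF_t$ be the finite $\sigma$-algebra generated by $Y_t$ and by the word
$w_1\cdots w_{n(t)}$. These $\sigma$-algebras increase with $t$. The next lemma
replaces the independence of the digits.

\begin{lemma}\label{unpred}
There is a function $\omega$ with $\omega(\ep)\to0$ as $\ep\to0$ and the following
property. For each $t\ge0$, let $\cE_t\subset[0,1]$ be a Borel set determined by
$\cF_t$, with $\Hk(\cE_t)\le\ep$. Then for every $N\ge1$,
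\[
\sum_{t=0}^N\PP(\theta_t\in\cE_t)\le\omega(\ep)N .
\]
\end{lemma}

\begin{proof}
Let $\omega_0(\ep)$ be the supremum of $\PP(Y\in E)$ over the Borel sets $E$ of
content at most $\ep$ which depend on finitely many of the letters
$w_0,w_{-1},\dots$ We first show that $\omega_0(\ep)\to0$.

Let $m^-$ be the conditional law of $w_1w_2\cdots$ given the past $(w_n)_{n\le0}$.
By the theorems of Birkhoff and of Shannon--McMillan--Breiman, both
$-\frac1n\log m^-[w_1\cdots w_n]$ and $-\frac1n\log m[w_1\cdots w_n]$ tend almost
surely to $h(m)$. Let $\Omega_j$ be the event that
\[
m^-[w_1\cdots w_n]\le\overline r^{\,-\kappa n}\,m[w_1\cdots w_n]\ \text{ for all }n\ge j,
\qquad\mu(B(Y,\rho))\le\rho^{2\kappa}\ \text{ for all }\rho\le1/j .
\]
Then $\PP(\Omega_j)\to1$. Let $U$ be an interval which is short in terms of $j$,
and let $n$ be the least integer with $\overline r^{\,n}\mathrm{diam}(K)\le|U|$.
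The cylinders of length $n$ whose projections meet $U$ have total $m$-mass at most
$\mu(3U)$. If $\Omega_j\cap\{Y\in U\}$ is not empty, then
$\mu(3U)\le(2|U|)^{2\kappa}$. Hence
\[
\PP\big(\Omega_j\cap\{Y\in U\}\ \big|\ (w_n)_{n\le0}\big)
\le\overline r^{\,-\kappa n}(2|U|)^{2\kappa}\lesssim|U|^\kappa .
\]
Summing over a cover of $E$ gives $\omega_0(\ep)\le1-\PP(\Omega_j)+O(\ep)$ when
$\ep$ is small in terms of $j$. Thus $\omega_0(\ep)\to0$.

Now fix $n$ and the word $v=w_1\cdots w_n$. There are $O(1)$ integers $t$ with
$n(t)=n$. For each of them $|r_v|\asymp2^{-t}$, so $Y_t$ has $O(1)$ possible
values. Let $E_v$ be the union of the corresponding sets
$f_v^{-1}(Y_t+2^{-t}\cE_t)$. Its content is $O(\ep)$. If $n(t)=n$ and
$\theta_t\in\cE_t$, then $\pi(w_{n+1}w_{n+2}\cdots)\in E_{w_1\cdots w_n}$. By
stationarity, this last event has probability at most $\omega_0(O(\ep))$. It
remains to sum over $n$, using $n(N)=O(N)$.
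\end{proof}

\subsection{An estimate on clouds of lattices}

Given lattices $(z_i)_{i\in\cI}$, set $z_i(t)=a_tu(Y_t)z_i$. For integers
$t,s\ge0$, one has
\begin{equation}\label{cocycle}
\begin{split}
z_i(t+s)&=a_su(\vartheta)\,z_i(t)=u(-\theta_{t+s})\,a_su(\theta_t)\,z_i(t),\\
\text{where }\ \vartheta&=2^t(Y_{t+s}-Y_t)\in[0,1)\ \text{ satisfies }\
|\vartheta-\theta_t|\le2^{-s}.
\end{split}
\end{equation}

\begin{proposition}\label{surv}
Given $C_0\ge1$ and $\gamma\in(0,1]$, there is $c\in(0,\gamma/4]$ with the
following property. Let $\ell$ and $N\ge\ell^3$ be integers, let
$2^{-c\ell}\le p\le\ell/N$, and let $(z_i)_{i\in\cI}$ be a family of at most
$2^{C_0\ell}$ lattices. Assume that:
\begin{itemize}
\item[(i)] $\cI\supset\cI_0\supset\cI_1\supset\dots\supset\cI_{2N}$, where $\cI_t$
is determined by $\cF_t$, and $\sys(z_i(t))\ge p$ whenever $i\in\cI_t$;
\item[(ii)] $\nu$ is a measure on $\cI$ of mass at most $1$, determined by
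$\cF_N$, such that for every $i\in\cI$,
\[
\nu\{j:\dist(z_i,z_j)<2^{-C_0\ell}\}\le2^{-\gamma\ell}.
\]
\end{itemize}
Then the inequality
\begin{equation}\label{eqsurv}
\nu(\cI_{2N})\le2^{-cpN}\,\nu(\cI_N)+2^{-\gamma\ell/2}
\end{equation}
holds with probability $1-o(1)$ as $\ell\to+\infty$, uniformly in the other data.
\end{proposition}

\subsection{Deduction of Theorem \ref{main}}

Multiplying $\psi$ by a small constant, we may assume that
$\varphi(q):=q\psi(q)\le1$. Suppose that $\mu(W(\psi))<1$. Since $\mu$ has no
atom, there is $\ep\in(0,1)$ such that the set
\[
B=\{x\in\R:\ \|qx\|\ge\ep\psi(q)\text{ for all }q\ge1\}
\]
satisfies $\mu(B)>0$. Set
\[
\alpha_n=\PP\big(f_{w_1\cdots w_n}(K)\cap B\ne\emptyset\big),\qquad
s_k=2^k\varphi\big(2^{2^{k+1}}\big).
\]
The sequence $(\alpha_n)$ is non-increasing. We will find an integer $k_0$ such
that, for all large $k$,
\begin{equation}\label{key}
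\min(s_k,k)\lesssim k\,\big(h_{2^{k-k_0}}-h_{2^{k+k_0}}\big)
+\big(\alpha_{2^{k-k_0}}-\alpha_{2^{k+k_0}}\big)+2^{-k},
\end{equation}
with a constant independent of $k$.

Let $\gamma=\min(1,\frac\kappa3\log(1/\overline r))$, let $C_0$ be large in terms
of $S$, and let $c$ be given by Proposition \ref{surv}. For large $k$, set
\[
N=2^k,\qquad\ell=\lceil2k/c\rceil,\qquad
n_1=\Big\lfloor\frac N{\log(1/\underline r)}\Big\rfloor,\qquad
n_2=\Big\lceil\frac{2N}{\log(1/\overline r)}\Big\rceil .
\]
Then $n_1\le n(N)\le n(2N)\le n_2$, and
$2^{k-k_0}\le n_1\le n_2+\ell\le2^{k+k_0}$ for some $k_0$ depending only on $S$.
Consider the three consecutive words
\[
P=w_{1-\ell}\cdots w_0,\qquad M=w_1\cdots w_{n_1},\qquad M'=w_{n_1+1}\cdots w_{n_2}.
\]
The point $f_P(Y)$ has law $\mu$. By the chain rule and stationarity,
\begin{equation}\label{info}
I(P;M'\mid M)=\sum_{i=0}^{\ell-1}(h_{n_1+i}-h_{n_2+i})\le\ell\,(h_{n_1}-h_{n_2+\ell}).
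\end{equation}

\subsubsection*{Step 1: the cloud}
Let $\cI=\Lambda^\ell$. For $v\in\cI$, write $r_v=\epsilon_v2^{-\tau_v}$ with
$\epsilon_v=\pm1$, and set $z_v=a_{\tau_v}u(\epsilon_vf_v(0))\Z^2$. For all $t$
and $y$,
\begin{equation}\label{dani}
a_tu(y)z_v=a_{t+\tau_v}\,u(\epsilon_vf_v(y))\,\Z^2 .
\end{equation}
The sets
\[
\cI_t=\{v\in\cI:\ f_v\circ f_{w_1\cdots w_{n(t)}}(K)\cap B\ne\emptyset\}
\]
are non-increasing in $t$, and $\cI_t$ is determined by $\cF_t$.

Let $x\in B$ and $0\le s\le4N$. If a non-zero vector
$(2^{s/2}(n\pm qx),2^{-s/2}q)$ of $a_su(\pm x)\Z^2$ has length less than $1$, then
$1\le|q|\le2^{2N}$. Its squared length is then at least
$|q|\,\|qx\|\ge\ep\varphi(2^{2N})$. Now if $v\in\cI_t$, there is
$y=Y_t+O(2^{-t})$ with $f_v(y)\in B$. By \eqref{dani}, there is thus a constant
$\ep'>0$ such that $\sys(z_v(t))\ge\ep'\varphi(2^{2N})$ for $t\le2N$ and
$v\in\cI_t$. So (i) holds with
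\[
p=\min\big(\ep'\varphi(2^{2N}),\,k/N\big),\qquad\text{that is,}\qquad pN=\min(\ep's_k,k).
\]
If $p<N^{-2}$, then \eqref{key} is trivial. We assume from now on that
$p\ge N^{-2}$, so that $2^{-c\ell}\le p\le\ell/N$.

\subsubsection*{Step 2: the weights}
Let $\rho=\overline r^{\,\ell}$. Set $\nu(v)=\PP(P=v\mid M)$ if
\begin{equation}\label{goodword}
\PP(P=v\mid M)\le2^{\gamma\ell}m[v]\qquad\text{and}\qquad
\sum_{v'\in\cI:\ |f_{v'}(0)-f_v(0)|\le2\rho}m[v']\le\rho^\kappa,
\end{equation}
and $\nu(v)=0$ otherwise. This measure is determined by $M$, hence by $\cF_N$. We
claim that
\begin{equation}\label{nuP}
\PP(\nu(P)>0)=1-o(1)\qquad\text{as }k\to+\infty.
\end{equation}
Indeed, the logarithm of $\PP(P=v\mid M)/m[v]$ at $v=P$ has expectation
\[
I(P;M)\le H(P)-\ell h(m)=o(\ell),
\]
and its negative part has bounded expectation. By Markov's inequality, $v=P$
satisfies the first condition in \eqref{goodword} with probability $1-o(1)$. For
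$v=P$, the sum in the second condition is at most $\mu(B(f_P(Y),O(\rho)))$. This
is at most $\rho^\kappa$ with probability $1-o(1)$, which proves \eqref{nuP}.

Let us check (ii). Fix $v$. Let $v',v''$ be two words with $r_{v'}=r_{v''}$ whose
lattices are within $2^{-C_0\ell}$ of $z_v$. Applying $a_{-\tau_{v'}}$, we see
that $u(\epsilon_{v'}f_{v'}(0))\Z^2$ and $u(\epsilon_{v'}f_{v''}(0))\Z^2$ are at
distance $O(2^{-C_0\ell}\underline r^{-\ell})$. If $C_0$ is large, this forces
$\|f_{v'}(0)-f_{v''}(0)\|\le\rho$. So, for each value of the slope, the points
$f_{v'}(0)$ lie in $O(1)$ intervals of length $2\rho$. There are at most
$(\ell+1)^{\#\Lambda}$ slopes. By \eqref{goodword}, the $\nu$-mass of all these
words is $O((\ell+1)^{\#\Lambda}2^{\gamma\ell}\rho^\kappa)$. Since
$\rho^\kappa\le2^{-3\gamma\ell}$, this is at most $2^{-\gamma\ell}$ for large $k$.

\subsubsection*{Step 3: the cost of avoiding the cusp}
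Let $\Omega$ be the event \eqref{eqsurv}. It is determined by $(M,M')$, as are
$\nu$, $\cI_N$ and $\cI_{2N}$. By Proposition \ref{surv}, $\PP(\Omega)=1-o(1)$.
Define a positive function of $(P,M,M')$ by
\[
\Theta=\begin{cases}
\frac12+\frac12\,2^{cpN}\,\mathbf 1_{\{P\in\cI_{2N}\}}&\text{on }\Omega\cap\{\nu(P)>0\}\cap\{P\in\cI_N\},\\
1&\text{elsewhere.}
\end{cases}
\]
Let $\widetilde\PP$ be the law of $(P,M,M')$ under which $(P,M)$ and $(M,M')$ keep
their distributions, while $P$ and $M'$ are independent given $M$. The relative
entropy of the true law with respect to $\widetilde\PP$ is $I(P;M'\mid M)$. By
Jensen's inequality,
\begin{equation}\label{dv}
I(P;M'\mid M)\ge\EE\log\Theta-\log\widetilde\EE\,\Theta .
\end{equation}
On $\Omega$, by \eqref{eqsurv} and $cpN\le\gamma\ell/4$,
\[
\widetilde\EE(\Theta\mid M,M')=1-\tfrac12\nu(\cI_N)+\tfrac12\,2^{cpN}\nu(\cI_{2N})
\le1+2^{-\gamma\ell/4}\le1+N^{-2}.
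\]
Outside $\Omega$, this conditional expectation is $1$. Hence
$\log\widetilde\EE\,\Theta\le2N^{-2}$.

If $f_P(Y)\in B$, then $P\in\cI_{2N}$. So, by \eqref{nuP}, for large $k$ the
function $\Theta$ equals $\frac12+\frac122^{cpN}\ge2^{cpN/2}$ with probability at
least $\mu(B)/2$. On the other hand, $\Theta\ge1/2$ everywhere, and $\Theta<1$
only if $P\in\cI_N\setminus\cI_{2N}$. This last event has probability at most
$\alpha_{\ell+n_1}-\alpha_{\ell+n_2}$. Therefore
\[
\EE\log\Theta\ge\tfrac14\,c\,\mu(B)\,pN-(\alpha_{\ell+n_1}-\alpha_{\ell+n_2}).
\]
Together with \eqref{info} and \eqref{dv}, this proves \eqref{key}.

\subsubsection*{Step 4: summation}
Since $\varphi$ is non-increasing, the sum of $\psi(q)$ over
$2^{2^{k+1}}\le q<2^{2^{k+2}}$ is at most $2s_k$. In this range, $\log\log q>k$.

In case (1), it follows that $\sum s_k/k=+\infty$, hence
$\sum\min(s_k,k)/k=+\infty$. But the two differences in \eqref{key} are summable,
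because $(h_n)$ and $(\alpha_n)$ are monotonic and bounded. Dividing \eqref{key}
by $k$ and summing gives a contradiction.

In case (2), $\sum\min(s_k,k)=+\infty$. The numbers $e_k=h_{2^k}-h(m)$ are
summable, by Cauchy's condensation test. Summing by parts,
\[
\sum_kk\,(e_{k-k_0}-e_{k+k_0})\lesssim1+\sum_ke_k<+\infty .
\]
So the right-hand side of \eqref{key} is summable, which is again a
contradiction. This proves Theorem \ref{main}, assuming Proposition \ref{surv}.
\qed

\section{Proof of Proposition \ref{surv}}\label{sec-surv}

The constants are chosen in the following order. First,
\[
C_1=9C_0/\kappa,\qquad\eta=\gamma/(4C_1).
\]
Next, $\sigma\in(0,\eta/1000]$ is at most a small absolute multiple of $\kappa$,
as required in Lemma \ref{hit}. Then Lemma \ref{proj} provides an integer $T$, and
Lemma \ref{growth} provides an integer $J$. The constant $c$ is chosen last. Let
$D$ be the least multiple of $2TJ$ above $C_1\ell$, and set
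\[
d=D/J,\qquad d'=d/T .
\]
Thus $\ell$, $D$, $d$ and $d'$ are comparable. Every $o(\cdot)$ refers to
$\ell\to+\infty$ and is uniform in the measures involved. We require $c$ to be so
small that $c\ell\le\sigma d'$. Then, for large $\ell$,
\begin{equation}\label{prange}
2^{-\sigma d'}\le p\le\ell^{-2}\le1/D .
\end{equation}

\subsection{Entropy of projections}

For a bounded random vector $\xi$, let $H_n(\xi)$ be its entropy with respect to
the dyadic cubes of side $2^{-n}$, which we call cubes of level $n$. Let
$\cN_\delta(E)$ be the least number of balls of radius $\delta$ covering $E$. We
use Bourgain's projection theorem \cite{Bo}, in the form of \cite[Theorem 1]{He}.
There the exponent of $\cN_\delta(E)$ is fixed in advance; the uniform statement
below follows by compactness.

\begin{theorem}[\cite{Bo,He}]\label{bourgain}
For every $\zeta\in(0,1)$ there is $\ep>0$ such that the following holds for small
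$\delta$. Let $E\subset[0,1]^3$ satisfy
$\delta^{-\zeta}\le\cN_\delta(E)\le\delta^{-3+\zeta}$, and let $e$ be a random unit
vector. Assume that for all $\rho\ge\delta$, all $x$ and all unit vectors $e'$,
\[
\cN_\delta(E\cap B(x,\rho))\le\delta^{-\ep}\rho^\zeta\cN_\delta(E),\qquad
\mathrm{Prob}(|e\cdot e'|\le\rho)\le\delta^{-\ep}\rho^\zeta .
\]
Then, with probability at least $1-\delta^\ep$, every $E'\subset E$ with
$\cN_\delta(E')\ge\delta^\ep\cN_\delta(E)$ satisfies
$\cN_\delta(e\cdot E')\ge\delta^{-\ep}\cN_\delta(E)^{1/3}$.
\end{theorem}

Set $\pi_1^\theta\xi=R_\xi(\theta)$ and
$\pi_2^\theta\xi=(R_\xi(\theta),R'_\xi(\theta))$. A finite measure $\lambda$ is
called \emph{flat at level $b$} if
\begin{equation}\label{flat}
\lambda(Q')\le2^{-(3-\sigma)d'}\lambda(Q)
\end{equation}
whenever $Q'\subset Q$ are cubes of levels $b+d'$ and $b$. A sum of measures which
are flat at level $b$ is flat at level $b$.

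\begin{lemma}\label{proj}
There are $T\in\N$ and $c_1>0$, depending only on $\kappa$ and $\sigma$, with the
following property. Let $A$ be fixed and let $\Xi$ be $A$-Frostman. Let $\xi$ be a
random point of $[0,1)^3$. For $0\le i<T$, let $\mathsf f_i$ be the supremum of
the masses of the measures which are flat at level $id'$ and dominated by the law
of $\xi$. Set $\mathsf f=\sum_i\mathsf f_i$. Then
\begin{align}
\int H_d(\pi_2^\theta\xi)\,d\Xi(\theta)&\ge\tfrac23H_d(\xi)-o(d),\label{proj2}\\
\int H_d(\pi_1^\theta\xi)\,d\Xi(\theta)&\ge\tfrac13H_d(\xi)
+c_1\big(H_d(\xi)-\sigma d-3\,\mathsf f\,d\big)-o(d).\label{proj1}
\end{align}
\end{lemma}

\begin{proof}
Let $\theta_1,\theta_2,\theta_3$ be independent with law $\Xi$, and let
$\mathcal V=\prod_{i<j}|\theta_i-\theta_j|$. The expectation of
$\log(1/\mathcal V)$ is $O_A(1)$. The polynomials $(\theta-\theta_i)^2$ form a
basis of the polynomials of degree at most $2$, with determinant comparable to
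$\mathcal V$. The $i$-th of them spans the kernel of $\pi_2^{\theta_i}$. So, in
this basis, the two other coordinates of $R_\xi$ are linear functions of
$\pi_2^{\theta_i}\xi$, of norm $O(1/\mathcal V)$. Han's inequality gives
\[
\sum_iH_d(\pi_2^{\theta_i}\xi)\ge2H_d(\xi)-O(1+\log(1/\mathcal V)),
\]
and \eqref{proj2} follows. In the same way, $\xi$ is a linear function of
$(\pi_1^{\theta_i}\xi)_{i\le3}$ of norm $O(1/\mathcal V)$. Hence, for every $n$,
\begin{equation}\label{third}
\int H_n(\pi_1^\theta\xi)\,d\Xi(\theta)\ge\tfrac13H_n(\xi)-O_A(1).
\end{equation}

To prove \eqref{proj1}, we use the usual decomposition into regular pieces. Call a
measure \emph{regular} if, for each $1\le i\le T$, the cubes of level $id'$ which
it charges have equal masses up to a factor $2$. Discard the cubes of level $d$ of
mass less than $2^{-4d}$; their total mass is at most $2^{-d}$. Then, for
$i=T,T-1,\dots,1$ in turn, sort the cubes of level $id'$ into at most $4d+1$
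classes according to their remaining mass, and keep the heaviest class. This
extracts a regular piece carrying a proportion at least $(4d+1)^{-T}$ of the mass.
Repeat the extraction on what is left. The law of $\xi$ is thus split into
$d^{O(T)}$ regular pieces and a remainder of mass $o(1)$. Conditioning on the
piece lowers $H_d(\xi)$ by $o(d)$, and does not increase $H_d(\pi_1^\theta\xi)$.

Consider one piece, and let $2^{\beta_i}$ be the number of cubes of level $id'$
which it charges. If $\beta_{i+1}-\beta_i\ge(3-\sigma)d'+2$ for some $i$, the piece
is flat at level $id'$. Such pieces have total mass at most $\mathsf f$. Call a
piece \emph{active} if it is not of this kind and $\beta_T\ge\sigma d$. The total
mass $\mathsf a$ of the active pieces satisfies
\begin{equation}\label{active}
H_d(\xi)\le\sigma d+3d\,(\mathsf f+\mathsf a)+o(d).
\end{equation}

Let $\xi'$ be distributed according to an active piece. Choose $0\le i\le T$
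minimizing $\beta_i-\sigma id'/2$. Then $\beta_j-\beta_i\ge\sigma(j-i)d'/2$ for
$j\ge i$. Also $\beta_i\le\sigma d/2$, because $\beta_0=0$. So
$\beta_T-\beta_i\ge\sigma d/2$, and $n:=d-id'\ge\sigma d/6$. Set $\delta=2^{-n}$.
Condition $\xi'$ on a cube of level $id'$, and rescale this cube to $[0,1)^3$. Let
$E$ be the union of the cubes of side $\delta$ charged by the resulting measure.
Then
\[
\delta^{-\sigma/2}\lesssim\cN_\delta(E)\lesssim\delta^{-3+\sigma},\qquad
\cN_\delta(E\cap B(x,\rho))\lesssim(2^{d'}\rho)^{\sigma/2}\cN_\delta(E)
\quad(\rho\ge\delta),
\]
and $2^{d'}\le\delta^{-6/(\sigma T)}$. Let $\ep$ be given by Theorem
\ref{bourgain} for $\zeta=\min(\sigma/3,\kappa/2)$, and fix $T\ge12/(\sigma\ep)$.
By \eqref{sublevel}, the direction of the linear form $\pi_1^\theta$ satisfies the
hypothesis of that theorem when $\theta$ has law $\Xi$.

Call a dyadic interval of length $\delta$ \emph{heavy} if its mass under the
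projected measure exceeds $\delta^{\ep/2}\cN_\delta(E)^{-1/3}$. There are at most
$\delta^{-\ep/2}\cN_\delta(E)^{1/3}$ heavy intervals. By Theorem \ref{bourgain},
for $\theta$ outside a set of $\Xi$-measure $\delta^\ep$, their total mass is
$O(\delta^\ep)$. So the $\Xi$-average of the entropy of the projection at scale
$\delta$ is at least $\frac13(\beta_T-\beta_i)+\frac\ep2n-o(d)$. Now
\[
H_d(\pi_1^\theta\xi')\ge H_{id'}(\pi_1^\theta\xi')
+H_d\big(\pi_1^\theta\xi'\ \big|\ \text{cube of level $id'$ containing }\xi'\big)-O(1).
\]
Bounding the first term by \eqref{third}, we get
\[
\int H_d(\pi_1^\theta\xi')\,d\Xi(\theta)\ge\tfrac13H_d(\xi')+\tfrac1{12}\ep\sigma d-o(d).
\]
For the other pieces we use \eqref{third}. By \eqref{active}, this proves
\eqref{proj1} with $c_1=\ep\sigma/36$.
\end{proof}

\subsection{Growth of entropy in the space of lattices}

Let $X'=\{\sys\ge2^{-2d}\}$. Take a maximal $2^{-3d}$-separated subset of $X'$,
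and divide $X'$ into cells by assigning each point $z$ to a nearest point $x$ of
this subset. By (L1), one can write $z=\exp(\xi(z))x$ with
$\|\xi(z)\|\lesssim2^{-3d}$. For an integer $b\ge3d$, let $\cQ_b$ be the partition
of $X'$ according to the cell of $z$ and to the cube of level $b$ containing
$\xi(z)$. These partitions are nested. The partition $\cQ_b$ has $O(2^{3b})$
atoms, each of diameter $O(2^{-b})$, and a ball of radius $2^{-b}$ meets $O(1)$ of
them.

For a measure on $X'$, flatness at level $b$ is defined by \eqref{flat}, with
atoms of $\cQ_{b+d'}$ and $\cQ_b$ in place of cubes. A probability measure on $X'$
\emph{has a flat part} if it dominates a measure of mass at least $\sigma/T$ which
is flat at some level $b\in d'\N\cap[4d,7D]$.

Fix a $C^2$ function $\chi:\R\to[0,1]$ which vanishes outside $(\eta/200,6)$,
equals $1$ on $[\eta/100,5]$, and is non-increasing on $[5,6]$. Set
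$\chi_j=\chi(j/J)$. We take $J\ge1000/\eta$, so that $\chi_j=0$ for $j\le5$. For a
probability measure $\lambda$ on $X'$, let
\[
\Phi(\lambda)=\frac1J\sum_j\chi_j\,H(\lambda,\cQ_{jd}).
\]
For large $\ell$, one has $H(\lambda,\cQ_{4D})\le\Phi(\lambda)\le110D$.

\begin{lemma}\label{growth}
Let $c_2=c_1\eta/40$, and let $J$ be large enough in terms of $c_1$ and $\eta$.
Let $\lambda$ be a finitely supported probability measure on $\{\sys\ge p\}$ which
has no flat part and satisfies $\Phi(\lambda)\ge\eta D$. Then
\[
\Hk\big\{\theta\in[0,1]:\ \Phi\big((a_du(\theta))_*\lambda\big)<\Phi(\lambda)+c_2d\big\}=o(1).
\]
\end{lemma}

\begin{proof}
Let $Z$ have law $\lambda$, and let $g=a_du(\theta)$. By \eqref{prange}, both $Z$
and $gZ$ lie in $X'$. Set $\mathsf H_j=H(\lambda,\cQ_{jd})$, and let $b=jd$ with
$\chi_j\ne0$.

Suppose that $gz_1$ and $gz_2$ lie in the same atom of $\cQ_b$. Then
$z_2=\exp(\xi)z_1$ with $\|\Ad(g)\xi\|\lesssim2^{-b}$. By \eqref{ad},
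\[
\|\xi\|\lesssim2^{d-b},\qquad|\pi_2^\theta\xi|\lesssim2^{-b},\qquad
|\pi_1^\theta\xi|\lesssim2^{-b-d}.
\]
If moreover $z_1$ and $z_2$ lie in the same cell, then (L1) and the
Baker--Campbell--Hausdorff formula give
$\xi(z_2)-\xi(z_1)=\xi+O(2^{-3d}\|\xi\|)=\xi+O(2^{-b-2d})$. So the atom of $\cQ_b$
containing $gZ$ determines, up to $O(1)$ possibilities, the following three
objects: the atom of $\cQ_{b-d}$ containing $Z$, the square of level $b$
containing $\pi_2^\theta\xi(Z)$, and the interval of level $b+d$ containing
$\pi_1^\theta\xi(Z)$. The atom of $\cQ_b$ containing $Z$ determines the first two
of them up to $O(1)$ possibilities. By the chain rule,
\[
H(g_*\lambda,\cQ_b)\ge\mathsf H_{j-1}+H_b\big(\pi_2^\theta\xi(Z)\mid\cQ_{b-d}\big)
+H_{b+d}\big(\pi_1^\theta\xi(Z)\mid\cQ_b\big)-O(1).
\]

Let $A$ be fixed and let $\Xi$ be $A$-Frostman. Apply Lemma \ref{proj} to the
rescaled conditional laws of $\xi(Z)$ on the atoms of $\cQ_{b-d}$ and of $\cQ_b$.
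Since $\lambda$ has no flat part, the average of $\mathsf f$ over the atoms of
$\cQ_b$ is at most $\sigma$. Hence
\[
\int H(g_*\lambda,\cQ_b)\,d\Xi\ge\frac{\mathsf H_{j-1}+\mathsf H_j+\mathsf H_{j+1}}3
+c_1(\mathsf H_{j+1}-\mathsf H_j-4\sigma d)-o(d).
\]
Multiply by $\chi_j/J$ and sum over $j$. The second differences of $(\chi_j)$ are
$O_\eta(J^{-2})$, and $\mathsf H_j=O(D)$. Summing the first term by parts, we get
\begin{equation}\label{phigain}
\int\Phi(g_*\lambda)\,d\Xi\ge\Phi(\lambda)-O_\eta(d/J)
+\frac{c_1}J\sum_j\chi_j(\mathsf H_{j+1}-\mathsf H_j)-24c_1\sigma d-o(d).
\end{equation}
Let $j_0=\lceil\eta J/100\rceil$. The sequence $(\chi_j)$ is non-increasing for
$j\ge j_0$ and has at most $6J$ non-zero terms. Therefore
\[
\eta D\le\Phi(\lambda)\le6\mathsf H_{j_0}+6\sum_{j\ge j_0}\chi_j(\mathsf H_{j+1}-\mathsf H_j).
\]
Since $6\mathsf H_{j_0}\le18j_0d+O(1)\le\eta D/2$, the sum in \eqref{phigain} is
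at least $\eta D/12$. Recall that $\sigma\le\eta/1000$. For $J$ large, and then
$\ell$ large in terms of $A$, we obtain
\[
\int\Phi(g_*\lambda)\,d\Xi\ge\Phi(\lambda)+2c_2d .
\]
So the set in the statement carries no $A$-Frostman measure, and its content is
$O(1/A)$. As $A$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Flat measures enter the cusp}

The proof of the next lemma follows an argument of Venkatesh \cite{Ve}, which is
also used in \cite{LM}.

\begin{lemma}\label{hit}
If $\sigma/\kappa$ is smaller than an absolute constant, there is $c_3>0$ with the
following property. Let $\lambda$ be a finitely supported probability measure on
$X'$ which is flat at a level $b\ge4d$, and let $\vartheta\in[0,1]$. Assume that
each atom of $\cQ_b$ charged by $\lambda$ contains a point $z$ with
$\sys(a_bu(\vartheta)z)\ge p/3$. Set $\lambda'=(a_{b+d'/2}u(\vartheta))_*\lambda$.
Then, for all $\theta\in[0,1]$ outside a Borel set of content $o(1)$,
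\[
\lambda'\big\{z:\ \sys(a_su(\theta)z)\le p/3\text{ for some integer }0\le s\le d\big\}
\ge c_3\,p\,\ell .
\]
\end{lemma}

\begin{proof}
Set $L=\lceil\sigma d'\rceil$ and $\tau=\lfloor c_0d'/4\rfloor$, so that
$\tau+L\le d$ and $p\ge2^{-L}$. In this proof the implied constants are absolute.

\emph{An upper bound for $\lambda'$.} Let $Q$ be an atom of $\cQ_b$ charged by
$\lambda$. Let $z_0\in Q$ be as in the assumption, and $z_1=a_bu(\vartheta)z_0$.
Every $z\in Q$ can be written $\exp(\xi)z_0$ with
$\xi=\xi(z)-\xi(z_0)+O(2^{-b-3d})$. By \eqref{ad}, the point $a_bu(\vartheta)z$ is
within $O(2^{-3d})$ of $u(s(z))z_1$, where
\[
s(z)=2^b\,\pi_1^\vartheta\big(\xi(z)-\xi(z_0)\big)=O(1).
\]
The set of $z\in Q$ for which $s(z)$ lies in a given interval of length $2^{-d'}$
meets $O(2^{2d'})$ atoms of $\cQ_{b+d'}$. By flatness, its mass is
$O(2^{(\sigma-1)d'}\lambda(Q))$. So, conditionally on $Q$, the sum of $s(z)$ and of
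an independent variable uniform in $[0,2^{-d'}]$ has density $O(2^{L})$. Apply
$a_{d'/2}$, use (L2) with $\sys(z_1)\gtrsim2^{-L}$, and sum over $Q$. For every
smooth $F\ge0$ with finite $C^1$ norm, this gives
\begin{equation}\label{upper}
\int F\,d\lambda'\lesssim2^{2L}\big(m_X(F)+2^{-2\tau}\|F\|_{C^1}\big).
\end{equation}

\emph{A test function.} Let $\phi_0(z)=\chi_0(\sys(z)/p)$, where $\chi_0\ge0$ is a
fixed non-zero smooth function supported in $[1/6,1/3]$. Then $m_X(\phi_0)\asymp p$
and $\mathcal S(\phi_0)^2\lesssim p$. Set
\[
\Psi=\sum_{s=0}^{L-1}\phi_0\circ a_s,\qquad\phi=\frac\Psi{1+\Psi}.
\]
We have $m_X(\Psi)\asymp pL$ and $pL\le1$. By (L3),
$m_X(\Psi^2)\lesssim(pL)^2+pL$. So, by the Cauchy--Schwarz inequality,
\[
m_X(\phi)\ge\frac{m_X(\Psi)^2}{m_X(\Psi+\Psi^2)}\gtrsim pL .
\]
Moreover $\phi\in C_c^\infty(X)$, $0\le\phi\le1$, and both $\|\phi\|_{C^1}$ and
$\mathcal S(\phi)$ are at most $2^{O(L)}$. It suffices to prove that the set
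\[
E=\Big\{\theta\in[0,1]:\ \int\phi(a_\tau u(\theta)z)\,d\lambda'(z)<\tfrac12m_X(\phi)\Big\}
\]
has content $o(1)$.

\emph{The content of $E$.} Suppose that $E$ carries an $A$-Frostman measure $\Xi$.
Here $A\ge1$ may depend on $\ell$. Let
\[
G(z)=\int\phi(a_\tau u(\theta)z)\,d\Xi(\theta)-m_X(\phi).
\]
Expand $m_X(G^2)$ as a double integral in $(\theta,\theta')$. The pairs with
$|\theta-\theta'|\le2^{-\tau/2}$ have mass $O(A2^{-\kappa\tau/2})$. To the other
pairs, apply (L3) with $g=u(2^\tau(\theta-\theta'))$. This gives
\[
m_X(G^2)\le A\,2^{-c_0\kappa\tau/2+O(L)}.
\]
Also $\|G^2\|_{C^1}\le2^{\tau+O(L)}$. By the definition of $E$ and by
\eqref{upper},
\[
2^{-2L}\lesssim m_X(\phi)^2\lesssim\Big(\int G\,d\lambda'\Big)^2
\le\int G^2\,d\lambda'\le A\,2^{-c_0\kappa\tau/2+O(L)}.
\]
If $\sigma/\kappa$ is small enough, this forces $A\ge2^{c_0\kappa\tau/4}$. By
Frostman's lemma, $\Hk(E)=o(1)$.
\end{proof}

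\subsection{End of the proof}

For $N\le t\le2N$ such that $\nu(\cI_t)>0$, define
\[
\lambda_t=\frac1{\nu(\cI_t)}\sum_{i\in\cI_t}\nu(i)\,\delta_{z_i(t)} .
\]
This measure is determined by $\cF_t$ and carried by $\{\sys\ge p\}$. A pair
$(i,j)$ is called \emph{distinguished} if $\dist(z_i,z_j)\ge2^{-C_0\ell}$.

\subsubsection*{Step 1: exceptional times}
For $0\le t\le2N$, let $\cE_t$ be the union of those of the following sets which
are defined.
\begin{itemize}
\item[(E1)] For each distinguished pair in $\cI_t$ with
$\dist(z_i(t),z_j(t))<2^{-3D/2}$, write $z_j(t)=\exp(\xi)z_i(t)$ as in (L1). Take
the set of $\theta\in[0,1]$ such that $|R_\xi(\theta)|\le2^{-D/2}\|\xi\|$.
\item[(E2)] If $\lambda_t$ satisfies the assumptions of Lemma \ref{growth}, take
the set in that lemma.
\item[(E3)] Whenever a measure $\lambda_{t_1}$ has a flat part, select one such
part and its level $b$, as a function of $\lambda_{t_1}$. For each $t_1$ such that
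$t=t_1+b+d'/2$, set $\vartheta=2^{t_1}(Y_t-Y_{t_1})$. Restrict the flat part to
the atoms of $\cQ_b$ which contain a point $z$ with
$\sys(a_bu(\vartheta)z)\ge p/3$. If the restriction is not zero, normalize it, and
take the set excluded in Lemma \ref{hit}.
\end{itemize}
The set $\cE_t$ is determined by $\cF_t$. By \eqref{sublevel} and the choice of
$C_1$, the sets in (E1) have total content $O(2^{2C_0\ell-\kappa D/4})=o(1)$.
There are boundedly many sets in (E3). Hence $\Hk(\cE_t)=o(1)$.

Call $t$ \emph{exceptional} if $\theta_t\in\cE_t$. By Lemma \ref{unpred} and
Markov's inequality, with probability $1-o(1)$ there are $o(N)$ exceptional times
in $[0,2N]$. We work on this event. We also assume that
$\nu(\cI_{2N})>2^{-\gamma\ell/2}$, since otherwise \eqref{eqsurv} holds.

\subsubsection*{Step 2: the cloud has positive dimension at most times}
Let $V_t$ be the maximum of $3D$ and of the numbers $-\log\dist(z_i(t),z_j(t))$,
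over the distinguished pairs in $\cI_t$. In a time at most $D$, distances change
by a factor $O(2^D)$. So $V_t=3D$ for $t<D$, and $V_{t+D}\le V_t+2D$ for all
$t\le2N-D$. We claim that
\begin{equation}\label{drift}
V_{t+D}\le\max(3D,\ V_t-D/3)\qquad\text{if $t$ is not exceptional.}
\end{equation}
Consider a distinguished pair in $\cI_{t+D}$. If its distance at time $t$ is at
least $2^{-3D/2}$, its distance at time $t+D$ is at least $2^{-3D}$. Otherwise,
let $\xi$ be as in (E1). By \eqref{cocycle}, $z_j(t+D)=\exp(\xi')z_i(t+D)$, where
$\xi'=\Ad(a_Du(\vartheta))\xi$ and $|\vartheta-\theta_t|\le2^{-D}$. Since
$\theta_t\notin\cE_t$, formula \eqref{ad} gives
\[
2^{D/2}\|\xi\|\lesssim\|\xi'\|\lesssim2^{-D/2}.
\]
As $\sys(z_i(t+D))\ge p$, fact (L1) shows that the new distance is comparable to
$\|\xi'\|$. This proves \eqref{drift}.

Along each residue class modulo $D$, consider the non-negative integer
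$\lceil3(V_t-3D)/D\rceil$. It starts at $0$ and increases by at most $6$ after an
exceptional time. When it is positive, it decreases after any other time. So the
number of $t\le2N$ with $V_t>3D$ is at most $7$ times the number of exceptional
times, and is therefore $o(N)$.

Suppose that $t\ge N$ and $V_t=3D$. Then no atom of $\cQ_{4D}$ contains both
points of a distinguished pair in $\cI_t$. By (ii), each atom has $\lambda_t$-mass
at most $2^{-\gamma\ell/2}$. Since $D\le2C_1\ell$, it follows that
\begin{equation}\label{start}
\Phi(\lambda_t)\ge H(\lambda_t,\cQ_{4D})\ge\gamma\ell/2\ge\eta D .
\end{equation}

\subsubsection*{Step 3: loss of mass}
Set $k_1=\lceil220J/c_2\rceil$ and $\Delta=k_1d+9D$, so that $\Delta=O(\ell)$. Call
$t\in[N,2N-\Delta]$ \emph{good} if $V_t=3D$ and if none of the times $t+jd'/2$,
$0\le j\le2\Delta/d'$, is exceptional. The number of these times is bounded. So,
for large $\ell$, there are at least $N/2$ good times. We claim that for some
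constant $c_4\in(0,1]$,
\begin{equation}\label{loss}
\nu(\cI_{t+\Delta})\le(1-c_4p\ell)\,\nu(\cI_t)\qquad\text{for every good }t.
\end{equation}
We may assume that $\nu(\cI_{t+\Delta})\ge(1-p\ell)\nu(\cI_t)$. Recall that
$p\ell\le1/\ell$.

Let $t'=t+kd$ with $0\le k<k_1$. By \eqref{cocycle}, the measure $\lambda_{t'+d}$
is within $1/\ell$, in total variation, of the image of
$(a_du(\theta_{t'}))_*\lambda_{t'}$ under the uniformly bi-Lipschitz map
$u(-\theta_{t'+d})$. The partitions defining $\Phi$ have $2^{O(\ell)}$ atoms, so
\[
\Phi(\lambda_{t'+d})=\Phi\big((a_du(\theta_{t'}))_*\lambda_{t'}\big)+O(1).
\]
Suppose that none of these measures $\lambda_{t'}$ has a flat part. Starting from
\eqref{start} and using (E2), we see by induction that $\Phi$ increases by at
least $c_2d/2$ at each of the $k_1$ steps. This contradicts $\Phi\le110D$.

So $\lambda_{t_1}$ has a flat part for some $t_1=t+kd$ with $k<k_1$. Let $b$ be
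its level, let $t_2=t_1+b+d'/2$, and let $\vartheta=2^{t_1}(Y_{t_2}-Y_{t_1})$. For
each $i$, the points $a_bu(\vartheta)z_i(t_1)$ and $z_i(t_1+b)$ differ by an
element $u(\theta)$ with $|\theta|\le1$. By (i), if $z_i(t_1)$ lies in one of the
atoms removed in (E3), then $i\notin\cI_{t_1+b}$. These atoms therefore have total
$\lambda_{t_1}$-mass at most $1/\ell$, and the restricted flat part has mass at
least $\sigma/(2T)$.

The time $t_2$ is not exceptional. By Lemma \ref{hit}, the indices
$i\in\cI_{t_1}$ such that
\[
\sys\big(a_su(\theta_{t_2})z_i(t_2)\big)\le p/3\qquad\text{for some integer }0\le s\le d
\]
have $\nu$-mass at least $\frac\sigma{2T}c_3p\ell\,\nu(\cI_{t_1})$. By
\eqref{cocycle}, such an index satisfies $\sys(z_i(t_2+s))<p$. Since
$t_2+d\le t+\Delta$, it does not belong to $\cI_{t+\Delta}$. This proves
\eqref{loss}.

Finally, choose at least $N/(2\Delta)$ good times which are $\Delta$-separated,
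and apply \eqref{loss} to each of them. Since $\Delta=O(\ell)$, we obtain
\[
\nu(\cI_{2N})\le\exp\Big(-\frac{c_4\,p\,\ell N}{2\Delta}\Big)\,\nu(\cI_N)
\le2^{-cpN}\nu(\cI_N),
\]
provided that $c$ is small enough. This proves Proposition \ref{surv}. \qed

\section{Applications of Theorem \ref{main}}\label{sec-appl}

\subsection{Proof of Corollary \ref{corlog}}

For each $j\ge1$, the function $\psi(q)=1/(jq\log(2q))$ falls under case (1) of
Theorem \ref{main}. This gives the first assertion.

Let $x$ be irrational, and suppose that $q\log q\,\|qx\|<\ep$ for infinitely many
$q$. By Legendre's theorem, when $q$ is large the corresponding fraction reduces
to a convergent of $x$, of denominator $q_n\le q$. Then
\[
\frac1{a_{n+1}+2}<q_n\|q_nx\|\le q\|qx\|<\frac\ep{\log q_n}.
\]
Since $\log q_n\ge(n-1)/2$, we get $\limsup a_n/n\ge1/(2\ep)$. Letting $\ep\to0$
gives the second assertion. \qed

\subsection{Proof of Corollary \ref{corsets}}

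(1) Take $f_i(x)=(x+i)/\beta$ for $0\le i<\beta$, and let $m$ be the law under
$\mu$ of the sequence of greedy digits in base $\beta$. This measure is ergodic,
and $m\circ\pi^{-1}=\mu$. The measure $\mu$ is exact dimensional \cite{FH}, and
its dimension is $h(m)/\log\beta>0$ by \cite{HR}. So Theorem \ref{main} applies.

(2) Under strong separation, the maps $f_i^{-1}$ define a conformal expanding map
near $K$, and $F$ is a compact invariant set for this map. By \cite{GP}, the set
$F$ carries an ergodic measure $\mu$ of dimension $\dim_HF$. This measure is exact
dimensional \cite{FH}, so $\dimm(\mu)=\dim_HF>0$. By Theorem \ref{main},
$\mu(F\cap W(\psi))=1$. Hence $\dim_H(F\cap W(\psi))\ge\dim_HF$. \qed

\begin{thebibliography}{99}

\bibitem{BH} T. B\'enard and W. He, \emph{Multislicing and effective
equidistribution for random walks on some homogeneous spaces}, preprint, 2024.

\bibitem{BHZ} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy for
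self-similar measures}, arXiv:2409.08061.

\bibitem{Bo} J. Bourgain, \emph{The discretized sum-product and projection
theorems}, J. Anal. Math. 112 (2010).

\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes,
\emph{Stationary measures and equidistribution for orbits of nonabelian semigroups
on the torus}, J. Amer. Math. Soc. 24 (2011).

\bibitem{Ca} L. Carleson, \emph{Selected problems on exceptional sets}, Van
Nostrand, 1967.

\bibitem{Da} E. Daviaud, \emph{An heterogeneous ubiquity theorem, application to
self-similar measures with overlaps}, arXiv:2204.01302.

\bibitem{EFS} M. Einsiedler, L. Fishman and U. Shapira, \emph{Diophantine
approximations on fractals}, Geom. Funct. Anal. 21 (2011).

\bibitem{FH} D.-J. Feng and H. Hu, \emph{Dimension theory of iterated function
systems}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{GP} D. Gatzouras and Y. Peres, \emph{Invariant measures of full dimension
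for some expanding maps}, Ergodic Theory Dynam. Systems 17 (1997).

\bibitem{He} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal
Geom. 7 (2020).

\bibitem{HL} Y. He and L. Liao, \emph{Hausdorff dimension of $\tau$-approximable
points on self-similar sets in $\R^d$}, arXiv:2608.15686.

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and
projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem{HR} F. Hofbauer and P. Raith, \emph{The Hausdorff dimension of an ergodic
invariant measure for a piecewise monotonic map of the interval}, Canad. Math.
Bull. 35 (1992).

\bibitem{Ho} B. Host, \emph{Nombres normaux, entropie, translations}, Israel J.
Math. 91 (1995).

\bibitem{JR} T. Jordan and A. Rapaport, \emph{Dimension of ergodic measures
projected onto self-similar sets with overlaps}, Proc. Lond. Math. Soc. 122
(2021).

\bibitem{KL} O. Khalil and M. L\"uthi, \emph{Random walks, spectral gaps, and
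Khintchine's theorem on fractals}, Invent. Math. 232 (2023).

\bibitem{KLW} D. Kleinbock, E. Lindenstrauss and B. Weiss, \emph{On fractal
measures and Diophantine approximation}, Selecta Math. 10 (2004).

\bibitem{KM} D. Kleinbock and G. Margulis, \emph{Logarithm laws for flows on
homogeneous spaces}, Invent. Math. 138 (1999).

\bibitem{LM} E. Lindenstrauss and A. Mohammadi, \emph{Polynomial effective density
in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$}, Invent. Math.
231 (2023).

\bibitem{Ma} K. Mahler, \emph{Some suggestions for further research}, Bull.
Austral. Math. Soc. 29 (1984).

\bibitem{SW} D. Simmons and B. Weiss, \emph{Random walks on homogeneous spaces and
Diophantine approximation on fractals}, Invent. Math. 216 (2019).

\bibitem{Ta} T. Tao, \emph{The logarithmically averaged Chowla and Elliott
conjectures for two-point correlations}, Forum Math. Pi 4 (2016).

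\bibitem{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds
and subconvexity}, Ann. of Math. 172 (2010).

\end{thebibliography}
\end{document}
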